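\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathsf H}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\dist}{\mathrm{dist}}
\addtocounter{section}{-1}

\title{\large\textbf{THE COST OF DISCONNECTING AN ARBITRARY SET\\ BY RANDOM INTERLACEMENTS}}
\author{Claude}
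\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability that random interlacements on $\Z^d$, $d\ge3$, at a level $u<u_*$, disconnect a finite set $A$ from infinity. Uniformly in $A$, minus its logarithm is comparable to $\cp(A)$, and it is equivalent to $(\sqrt{u_*}-\sqrt u)^2\cp(A)$ as soon as the equilibrium measure of $A$ is diffuse. Without this condition the equivalence fails, at every $u<u_*$. We obtain the same equivalence, with $u=0$, for the disconnection of connected sets by simple random walk. In particular, the lower bound of Li and Sznitman is sharp for every compact set, with no regularity assumption.
\end{abstract}

\section{Introduction}

The vacant set $\cV^u$ of random interlacements on $\Z^d$, $d\ge3$, introduced in \cite{Sz10}, percolates when the level $u$ lies below a critical value $u_*\in(0,\infty)$. It is then unlikely that a large set has no vacant connection to infinity. Because of the long-range dependence of the model, the cost of this event is governed by capacity rather than by surface area. This cost has been identified for the dilations of a fixed compact set with a sufficiently large interior. The aim of this article is to identify it without reference to any shape or scale.

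\medskip
Let us set up the problem and recall what is known; the notation is detailed in Section 1. For a non-empty finite set $A\subset\Z^d$, let
\[
\cD^u_A=\{A\text{ is not connected to infinity in }\cV^u\},
\]
and let $\cD_A$ be the same event with $\cV^u$ replaced by the complement of the range of a simple random walk. For a non-empty compact $K\subset\R^d$, let $K_N$ be the set of sites within sup-distance $1$ of $NK$. Li and Sznitman \cite{LS14} proved that, for $0<u\le u_{**}$,
\begin{equation}\label{LS}
\liminf_N N^{2-d}\log\PP[\cD^u_{K_N}]\ge-\tfrac1d(\sqrt{u_{**}}-\sqrt u)^2\,\cp_{\R^d}(K),
\end{equation}
where $u_{**}\ge u_*$ is an auxiliary critical level and $\cp_{\R^d}$ is the Brownian capacity. They asked for a matching upper bound. Sznitman \cite{Sz17}, for boxes, and Nitzschner and Sznitman \cite{NS20}, for general $K$, showed that, for $u$ below another critical level $\bar u\le u_*$,
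\begin{equation}\label{NS}
\limsup_N N^{2-d}\log\PP[\cD^u_{K_N}]\le-\tfrac1d(\sqrt{\bar u}-\sqrt u)^2\,\cp_{\R^d}(K^\circ),
\end{equation}
where $K^\circ$ is the interior of $K$. The analogues for the walk, which formally correspond to $u=0$, are in \cite{Li17,Li26} and \cite{Sz17,NS20}. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} then proved that $\bar u=u_*=u_{**}$. The exponential rate is therefore known under the regularity condition $\cp_{\R^d}(K^\circ)=\cp_{\R^d}(K)$; see \cite{Li26} for a recent account, and \cite{CMN26} for smooth domains in other strongly correlated models. For a set with empty interior, such as a flat disc, (\ref{NS}) gives no information. For a polar set, such as a segment in $\R^3$, $N^{d-2}$ is not even the right speed.

\medskip
We write $e_A$ for the equilibrium measure of $A$, $\cp(A)$ for its total mass, and we set
\[
m(A)=\sum_{x\in A}e_A(x)^2\le\cp(A).
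\]
The ratio $m(A)/\cp(A)$ is the average, under harmonic measure, of the probability of escaping from $A$. Here is our main result.

\begin{thm}\label{T1}
Let $0<u<u_*$ and $\ep>0$. For every non-empty finite $A\subset\Z^d$,
\begin{equation}\label{main}
\Big|\log\PP[\cD^u_A]+(\sqrt{u_*}-\sqrt u)^2\,\cp(A)\Big|\le\ep\,\cp(A)+C(u,\ep)\,m(A),
\end{equation}
and
\begin{equation}\label{order}
e^{-C(u)\,\cp(A)}\le\PP[\cD^u_A]\le e^{-c(u)\,\cp(A)}.
\end{equation}
\end{thm}

There is a companion statement for the walk.

\begin{thm}\label{T2}
Let $\ep>0$. For every finite connected $A\subset\Z^d$ containing $0$,
\begin{equation}\label{mainRW}
\big|\log P_0[\cD_A]+u_*\,\cp(A)\big|\le\ep\,\cp(A)+C(\ep)\,m(A).
\end{equation}
\end{thm}

These bounds give exact asymptotics along every sequence of sets with $m(A_n)=o(\cp(A_n))$. We single out two cases.

\begin{cor}\label{Cor}
{\rm i)} For every non-empty compact $K\subset\R^d$ and every $u>0$,
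\begin{align}
\lim_N N^{2-d}\log\PP[\cD^u_{K_N}]&=-\tfrac1d(\sqrt{u_*}-\sqrt u)_+^2\,\cp_{\R^d}(K),\label{K1}\\
\lim_N N^{2-d}\log P_0[\cD_{K_N}]&=-\tfrac1d\,u_*\,\cp_{\R^d}(K).\label{K2}
\end{align}
{\rm ii)} Let $d=3$ and $0<u<u_*$. For every sequence of finite connected sets $A_n\ni0$ with $|A_n|\to\infty$,
\[
-\log\PP[\cD^u_{A_n}]\sim(\sqrt{u_*}-\sqrt u)^2\,\cp(A_n),\qquad-\log P_0[\cD_{A_n}]\sim u_*\,\cp(A_n).
\]
\end{cor}

One would like to remove the term $m(A)$ and assume only that $\cp(A_n)\to\infty$. Proposition \ref{P:sharp} shows that this is impossible, for every $u\in(0,u_*)$.

When $A_n$ is a segment in $\Z^3$, the rate in ii) is the one found in \cite{GRS25} for a different quantity, the truncated two-point function. The upper bound in (\ref{order}) may be compared with the capacity bound of \cite{DGRSY} for Bernoulli percolation with parameter close to $1$.

\medskip
We now outline the proofs. The main new point is the upper bound on $\PP[\cD^u_A]$. A thin set can be disconnected at any distance from it, down to the lattice scale, so the coarse graining and the solidification estimates of \cite{NS20} do not apply. We use neither. Instead, we decompose an electrical current from $A$ to infinity into paths. Along these paths we place boxes, so small that each carries very little current. The boxes are good in essentially the sense of \cite{Sz17}, and the bad ones block a negligible part of the current. When disconnection occurs, most paths must therefore meet a box in which the occupation time is almost critical.

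The isomorphism theorem of \cite{Sz12} turns this into a property of a Gaussian free field. The Gaussian isoperimetric inequality then writes this field as a typical field plus a function of controlled energy, which replaces the union bound over interfaces. Integrating the gradient of this function along the paths bounds its energy from below. An isomorphism theorem was already used for disconnection in \cite{Sz15}, to compare level sets with $\cV^u$, which does not give the constant $u_*$. We use it only to measure occupation times.

The lower bounds follow the change of probability method of \cite{LS14}, with a tilt adapted to $A$ and a sprinkling that repairs local defects. For the walk, we tilt a Poisson cloud of excursions and glue them into one trajectory. The idea of comparing a cloud with a single walk appears in \cite{Li26}, with a mechanism tied to a macroscopic box. Ours relies on counting Eulerian circuits.

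\medskip
The plan is as follows. Section 1 fixes the notation and gathers the results we rely on. Section 2 constructs independent local copies of the interlacements. Section 3 proves the upper bound. Sections 4 and 5 prove the lower bounds for interlacements and for the walk. Section 6 puts these results together.

Positive constants are denoted by $c,c',C$ and may change from line to line. They depend on $d$, and on other parameters when we say so. They never depend on $A$.

\section{Some preliminary facts}

This section contains the notation, two elementary lemmas of potential theory, and the statements of the results on interlacements and on the free field that we use.

\medskip
We write $|\cdot|$ for the sup-norm and $\dist$ for the associated distance. A box is a set $B(x,r)=\{y\in\Z^d;|y-x|\le r\}$, and $r$ is its radius. We write $x\sim y$ for nearest neighbours, $\partial A$ for the outer boundary of $A$, and $\overline A=A\cup\partial A$. The set $A$ is connected to infinity in $V$ if some infinite self-avoiding nearest-neighbour path with values in $V$ starts in $A$. For a function $f$ and a finite set $B$, we put $f(B)=\sum_{x\in B}f(x)$ and $[f]_B=f(B)/|B|$.

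Under $P_x$, $X$ is the simple random walk with unit jump rate started at $x$, and $P_\sigma=\sum_x\sigma(x)P_x$. As usual, $H_A$, $\wt H_A$ and $T_A$ are the entrance time, the entrance time after the first jump, and the exit time. Let $g$ be the Green function, $g_0=g(0,0)$, and $G\sigma=\sum_yg(\cdot,y)\sigma(y)$. One has $g(x,y)\asymp(1+|x-y|)^{2-d}$, and $|g(x,y)-g(x',y)|\le C(1+|x-y|)^{1-d}$ for $x\sim x'$, see \cite{LL10}.

The Dirichlet form is $\cE(f)=\frac1{2d}\sum(f(x)-f(y))^2$, where the sum runs over non-oriented edges, and $\cE_Q(f)$ is the same sum over the edges inside $Q$. Let $\cH$ be the completion for $\cE$ of the finitely supported functions. Its elements tend to $0$ at infinity, and $\cE(G\sigma,f)=\langle\sigma,f\rangle$ for $f\in\cH$ and finitely supported $\sigma$.

For finite $A$, we set $e_A(x)=1_A(x)P_x[\wt H_A=\infty]$ and $h_A=Ge_A=P_\cdot[H_A<\infty]$, so that $\cE(h_A)=\cp(A)$. Recall that $\cp(B(x,r))\asymp r^{d-2}$ for $r\ge1$, and that $\cp(A)\ge c|A|^{(d-2)/d}$. If $\cp(A)\le1/\ep$, then $|A|\le C(\ep)$, and $m(A)\ge\cp(A)^2/|A|\ge c(\ep)$. Thus, for all non-empty $A$,
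\begin{equation}\label{absorb}
1\le\ep\,\cp(A)+C(\ep)\,m(A).
\end{equation}

For a finitely supported $\sigma\ge0$, define $\Psi_\sigma(y)=\sum_x\sigma(x)(1+|x-y|)^{1-d}$. Since $d\ge3$, we have $\sum_y(1+|x-y|)^{1-d}(1+|x'-y|)^{1-d}\le Cg(x,x')$, whence
\begin{equation}\label{riesz}
\sum_y\Psi_\sigma(y)^2\le C\langle\sigma,G\sigma\rangle.
\end{equation}

\begin{lem}\label{L:poinc}
Let $s\ge1$, and let $\phi\ge0$ be subharmonic at each point of $B(z,s)$.

{\rm i)} If $\phi\in\cH$, then $\phi(z)^2\le Cs^{2-d}\cE(\phi)$.

{\rm ii)} If $Q$ is a box containing $B(z,s+1)$, and $\phi$ vanishes on a non-empty $S\subset Q$, then $\phi(z)^2\le C(s^{2-d}+\cp(S)^{-1})\,\cE_Q(\phi)$.
\end{lem}

\begin{proof}
Let $\sigma$ be the exit distribution of $B(z,s)$ under $P_z$. Then $\phi(z)\le\langle\sigma,\phi\rangle$. Also $G\sigma\le g(z,\cdot)$, so $\langle\sigma,G\sigma\rangle\le Cs^{2-d}$. The Cauchy-Schwarz inequality gives i).

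For $x,x'\in Q$, sum the increments of $\phi$ along a path in $Q$ that stays at bounded distance from the segment $[x,x']$, and average over $x'$. This yields the classical bound
\[
|\phi(x)-[\phi]_Q|\le C\sum_{y,y'\in Q,\;y\sim y'}(1+|x-y|)^{1-d}\,|\phi(y)-\phi(y')|.
\]
By (\ref{riesz}), $|\langle\sigma',\phi\rangle-[\phi]_Q|^2\le C\langle\sigma',G\sigma'\rangle\,\cE_Q(\phi)$ for every probability $\sigma'$ on $Q$. Taking $\sigma'=\sigma$ and $\sigma'=e_S/\cp(S)$ gives ii).
\end{proof}

The next lemma is the standard path decomposition of a current, see Chapter 3 of \cite{LP16}.

\begin{lem}\label{L:paths}
Let $\sigma\ge0$ be finitely supported. There is a measure $\Pi$ on infinite self-avoiding nearest-neighbour paths $\gamma$ such that $\Pi[\gamma_0=x]=\sigma(x)$, $\Pi[y\in\gamma]\le c_1\Psi_\sigma(y)$ with $c_1=c_1(d)$, and
\begin{equation}\label{thomson}
\int\sup_n|f(\gamma_n)|\,d\Pi\le\langle\sigma,G\sigma\rangle^{1/2}\,\cE(f)^{1/2},\quad\text{for }f\in\cH.
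\end{equation}
\end{lem}

\begin{proof}
For $x\sim y$, put $j(x,y)=\frac1{2d}(G\sigma(x)-G\sigma(y))_+$, and let $j(x)=\sum_yj(x,y)$. Then $j(x)=\sigma(x)+\sum_yj(y,x)$. Let $\Pi$ govern the Markov chain on $\{j>0\}$ with initial measure $\sigma$ and transition probabilities $j(x,y)/j(x)$. Its paths are self-avoiding, as $G\sigma$ strictly decreases along them. By induction on $n$, $\sum_{i\le n}\Pi[\gamma_i=x]\le j(x)$. So the paths through $x$ have mass at most $j(x)\le c_1\Psi_\sigma(x)$, and those using the edge $(x,y)$ have mass at most $j(x,y)$. As $f$ vanishes at infinity, the left side of (\ref{thomson}) is at most $\sum_{x,y}j(x,y)|f(x)-f(y)|$. We conclude with the Cauchy-Schwarz inequality.
\end{proof}

We turn to random interlacements, see \cite{Sz10,Sz12}. Under $\PP$, $\omega$ is the Poisson cloud of doubly infinite continuous-time trajectories, with labels in $(0,\infty)$. The trajectories with label at most $u$ have trace $\cI^u$ and occupation field $L^u$, and $\cV^u=\Z^d\setminus\cI^u=\{L^u=0\}$. Those which hit a finite set $D$, followed from their entrance in $D$, form a Poisson process with intensity $uP_{e_D}$. In particular, $\EE[L^u_x]=u$ and $\PP[D\subset\cV^u]=e^{-u\,\cp(D)}$. We write $\theta(u)$ for the probability that $0$ is connected to infinity in $\cV^u$. It is positive for $u<u_*$.

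Let $\mathrm{Ex}(R,u)$ be the event that $\cV^u\cap B(0,R)$ has a cluster of diameter at least $R/5$. Let $\mathrm{Un}(R,u,v)$ be the event that any two clusters of $\cV^u\cap B(0,R)$ of diameter at least $R/10$ are connected in $\cV^v\cap B(0,2R)$. Theorem 1.2 of \cite{DGRST} states that, with $C$ depending on the levels,
\begin{align}
&\PP[0\text{ is connected in $\cV^u$ to }\{|x|=R\}]\le Ce^{-R^c},&&\text{for }u>u_*,\label{sub}\\
&\PP[\mathrm{Ex}(R,u)^c]+\PP[\mathrm{Un}(R,u,v)^c]\le Ce^{-R^c},&&\text{for }0<v<u<u_*.\label{super}
\end{align}

A free field is a centered Gaussian field with covariance $g$. Its Cameron-Martin space is $(\cH,\cE)$. By the isomorphism theorem of \cite{Sz12}, given $u>0$, an extension of the probability space carries free fields $\varphi$ and $\psi$, with $\varphi$ independent of $\omega$, such that
\begin{equation}\label{iso}
2L^u+\varphi^2=(\psi+\sqrt{2u})^2.
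\end{equation}
The Gaussian isoperimetric inequality \cite{Bo75} implies that, for a Borel set $T$ with $\PP[\psi\in T]\ge\frac12$ and for $t>0$, outside an event of probability at most $e^{-t}$,
\begin{equation}\label{borell}
\psi=\psi_0+\sqrt2f,\quad\text{for some $\psi_0\in T$ and $f\in\cH$ with }\cE(f)\le t.
\end{equation}

Finally, we use the Harris-FKG inequality for Poisson processes (Theorem 20.4 of \cite{LaPe}), and the following consequence of Jensen's inequality. If $\wt P$ has finite relative entropy $H(\wt P|P)$, and $Y\ge0$, then
\begin{equation}\label{entropy}
-\log E[e^{-Y}]\le H(\wt P|P)+\wt E[Y].
\end{equation}

\section{Local copies of the interlacements}

In this section we show that, once the level is measured by the local occupation time, the interlacements in well-separated boxes are sandwiched between independent interlacements. This is Proposition \ref{P:copies}. It is a variant of the couplings of \cite{Sz17}, and rests on the soft local times of \cite{PT15}.

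\medskip
Run the trajectories of $\omega$ one after the other, in the order of their labels. A \emph{stage} $\tau$ is a trajectory together with an instant along it, and $L^\tau_x$ is the total time spent at $x$ before $\tau$. The fields $L^\tau$ and $L^s$, for stages $\tau$ and levels $s$, form a totally ordered family. For a box $B$ and $s>0$, we define
\[
\cV(B,s)=\{L^\tau=0\},\quad\text{where $\tau$ is the first stage with }[L^\tau]_B=s.
\]
This set decreases with $s$, and
\begin{equation}\label{low}
[L^u]_B<s\quad\text{implies}\quad\cV(B,s)\subset\cV^u.
\end{equation}

Given integers $J,R\ge2$ and $y\in\Z^d$, we set $D_y=B(y,3R)$ and $U_y=B(y,3JR)$. Let $k_y$ be the image of $P_{e_{D_y}}$ under $X\mapsto X_{\cdot\wedge T_{U_y}}$. We denote by $\eta_y$ a Poisson process of labelled excursions with intensity $k_y\otimes ds$, and by $\Lambda^s_y$ the occupation field in $D_y$ of its excursions with label at most $s$. In this section, $\mathcal C$ is a finite set of sites at mutual distance at least $7JR$.

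\begin{lem}\label{L:slt}
Let $\lambda>1$ and $J\ge C(\lambda)$. One can couple $\omega$ with independent processes $\eta_y$, $y\in\mathcal C$, so that a.s., for all $y\in\mathcal C$ and $s>0$, there is a stage $\tau$ with $\Lambda^s_y\le L^\tau\le\Lambda^{\lambda s}_y$ on $D_y$.
\end{lem}

\begin{proof}
Let $D$ and $U$ be the unions of the $D_y$ and of the $U_y$. The successive excursions of $\omega$ from $D$ to $\partial U$ form a Markov chain. The first one starts according to $e_D/\cp(D)$. After an excursion ending at $z$, the next one starts according to
\[
P_z[H_D<\infty,X_{H_D}=\cdot\,]+P_z[H_D=\infty]\,e_D/\cp(D).
\]
By Proposition 1.5 of \cite{Sz17} (arXiv numbering), the measures $e_D$ and $P_z[H_D<\infty,X_{H_D}=\cdot\,]$, $z\notin U$, when restricted to $D_y$ and normalized, have densities with respect to $e_{D_y}/\cp(D_y)$ that tend to $1$ as $J\to\infty$, uniformly in all other parameters. So, for $J\ge C(\lambda)$, each initial or transition density $q$ of the chain with respect to $\sum_yk_y$ satisfies $q(w)\le\lambda q(w')$ whenever $w$ and $w'$ start in the same $D_y$.

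The soft local time construction (Section 4 of \cite{PT15}) realizes this chain from independent $\eta_y$, as a sequence of distinct points $(w_n,t_n)$ of $\sum_y\eta_y$, with the following properties. There is an increasing sequence of functions $G_n$, each a positive combination of such densities, for which $t_n=G_n(w_n)$, and the points $(w,t)$ with $t\le G_n(w)$ are exactly the first $n$ ones. If $i<n$ and $w_i,w_n$ start in the same $D_y$, it follows that
\[
t_i=G_i(w_i)\le\lambda G_i(w_n)\le\lambda t_n.
\]
Infinitely many excursions start in $D_y$, so their labels are unbounded. Hence $G_n\to\infty$, and all points of $\eta_y$ get used. We sample $\omega$ given its excursions. The stage $\tau$ is the end of the last excursion from $D_y$ with $t_n\le s$, or the start of the first excursion from $D_y$ if there is no such excursion.
\end{proof}

\begin{prop}\label{P:copies}
Let $\lambda>1$ and $J\ge C(\lambda)$. One can couple $\omega$ with independent pairs $(\eta_y,\omega_y)$, $y\in\mathcal C$, where $\omega_y$ has the law of $\omega$, so that the following holds. Write $L^s_y$ and $\cV^s_y$ for the objects attached to $\omega_y$. For each $s>0$ there is an event $E_y(s)$, determined by $(\eta_y,\omega_y)$, with
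\begin{equation}\label{Ey}
\PP[E_y(s)^c]\le C(\lambda,s)\,e^{-c(\lambda,s)R},
\end{equation}
on which
\begin{equation}\label{copy1}
L_y^{s/\lambda^2}\le\Lambda^s_y\quad\text{on }D_y,
\end{equation}
and, for every box $B\subset D_y$ of radius at least $R/2$,
\begin{equation}\label{copy2}
\cV_y^{\lambda^4s}\cap D_y\subset\cV(B,s)\cap D_y\subset\cV_y^{s/\lambda^4}.
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{L:slt} to $\omega$. Then, independently for each $y$, sample $\omega_y$ given $\eta_y$ according to the coupling of the same lemma for the set $\{y\}$. Let $E_y(s)$ be the event that, for all boxes $B$ as in the statement and all $t=\lambda^js$ with $j\in\{-4,\dots,4\}$,
\begin{equation}\label{lln}
[L^t_y]_B\text{ and }[\Lambda^t_y]_B\text{ belong to }(\lambda^{-1/2}t,\lambda^{1/2}t).
\end{equation}
The first average has mean $t$. For $x\in D_y$, the symmetry of the killed Green function gives $\EE[\Lambda^t_y(x)]=t(1-E_x[h_{D_y}(X_{T_{U_y}})])$, which lies in $[(1-CJ^{2-d})t,t]$. Both $L^t_y(B)$ and $\Lambda^t_y(B)$ are sums of a Poisson number, with mean $t\,\cp(D_y)\le CtR^{d-2}$, of i.i.d.\ terms. Each term is at most the total time a walk spends in $D_y$, which has an exponential tail on scale $R^2$. For large $J$, a Chernoff bound and a union bound over $B$ give (\ref{Ey}).

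We now work on $E_y(s)$, and all inequalities between fields hold on $D_y$. Let $t\in\{s/\lambda^2,s,\lambda^2s\}$. There are stages $\tau',\tau''$ of $\omega_y$ with
\[
\Lambda_y^{t/\lambda}\le L_y^{\tau'}\le\Lambda_y^t\le L_y^{\tau''}\le\Lambda_y^{\lambda t}.
\]
By (\ref{lln}), $L_y^{t/\lambda^2}(D_y)<L_y^{\tau'}(D_y)$ and $L_y^{\tau''}(D_y)<L_y^{\lambda^2t}(D_y)$. The fields of $\omega_y$ being totally ordered, we get
\begin{equation}\label{sand}
L_y^{t/\lambda^2}\le\Lambda^t_y\le L_y^{\lambda^2t},
\end{equation}
which contains (\ref{copy1}).

Next, there are stages $\tau_\pm$ of $\omega$ with $\Lambda_y^{s/\lambda^2}\le L^{\tau_-}\le\Lambda_y^{s/\lambda}$ and $\Lambda_y^{\lambda s}\le L^{\tau_+}\le\Lambda_y^{\lambda^2s}$. By (\ref{lln}), $[L^{\tau_-}]_B<s<[L^{\tau_+}]_B$. So the stage $\tau$ defining $\cV(B,s)$ lies between $\tau_-$ and $\tau_+$. By (\ref{sand}), $L_y^{s/\lambda^4}\le L^\tau\le L_y^{\lambda^4s}$, and (\ref{copy2}) follows.
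\end{proof}

\section{Currents and the upper bound}

The goal of this section is the following proposition, which contains the upper bounds on $\PP[\cD^u_A]$ in both (\ref{main}) and (\ref{order}).

\begin{prop}\label{P:upper}
Let $0<u<\beta<u_*$, $\kappa=\sqrt\beta-\sqrt u$, and $0<\ep<\frac18$. There is $\rho=\rho(u,\beta,\ep)\in(0,1)$ such that, for every finite $A$ and every measure $\mu$ on $A$ with $\max_x\mu(x)\le\rho$ and $G\mu\le1$,
\[
\PP[\cD^u_A]\le6\exp\{-(1-8\ep)\,\kappa^2\,\mu(A)\}.
\]
\end{prop}

The proof relies on three lemmas, for which we need some preparation. We set $M=\mu(A)$ and $\Psi=\Psi_\mu$. We may assume that $\kappa^2M\ge1$, since otherwise the bound is trivial. Choose $\alpha$ and $\lambda>1$ with
\[
\lambda^4\beta<\lambda^{-4}\alpha,\qquad\lambda^4\alpha<u_*,
\]
and fix $J$ as in Proposition \ref{P:copies}. Put $p=\frac12\theta(\lambda^4\alpha)$ and $\ep'=\ep p/(4c_1)$. In this section, constants may depend on $u,\beta,\ep$, but not on $\rho$ or $\mu$.

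\medskip
We first attach a scale to each site. Let $a=2d+5$, and let $R(y)$ be the largest integer $R\ge0$ such that $R^a\Psi\le1$ on $B(y,R)$. We write $B_y=B(y,R(y))$. The function $R(\cdot)$ is $1$-Lipschitz and tends to infinity at infinity, and
\begin{equation}\label{small}
\mu(y)\le\Psi(y)\le R(y)^{-a}.
\end{equation}
Splitting the sum defining $\Psi(y)$ at distance $n$ gives $\Psi(y)\le C\rho n+Cn^{-1}G\mu(y)$. Hence $\Psi\le C\sqrt\rho$, and therefore
\[
R(y)\ge R_0\text{ for all }y,\quad\text{where $R_0=R_0(\rho)\to\infty$ as }\rho\to0.
\]
If $R(y)=R$, then $\Psi>(R+1)^{-a}$ somewhere in $B(y,R+1)$. By (\ref{riesz}), $\sum_z\Psi(z)^2\le CM$, so
\begin{equation}\label{count}
n_R:=|\{y;R(y)=R\}|\le CR^{d+2a}M.
\end{equation}

A \emph{class} is a non-empty intersection $\mathcal C$ of a set $\{y;R(y)=R\}$ with a coset of $7JR\,\Z^d$. We give it the weight $w_{\mathcal C}=(7J)^{-d}R^{-d-2}$. When $R_0\ge2$, the weights sum to at most $1$. We apply Proposition \ref{P:copies} to every class, sampling these couplings, as well as the pair $(\varphi,\psi)$ of (\ref{iso}), independently given $\omega$.

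With $R=R(y)$, we call $y$ \emph{good} if $E_y(\alpha)\cap E_y(\beta)$ occurs and $\omega_y$ satisfies the translates to $y$ of $\mathrm{Ex}(R,\lambda^4\alpha)$ and $\mathrm{Un}(R+2,\lambda^{-4}\alpha,\lambda^4\beta)$. Otherwise $y$ is \emph{bad}. We let $\xi_y$ be the indicator of the event that $E_y(\alpha)$ occurs and $y$ is connected to infinity in $\cV_y^{\lambda^4\alpha}$. By (\ref{super}) and (\ref{Ey}), for large $R_0$,
\begin{equation}\label{probs}
\PP[y\text{ is bad}]\le Ce^{-cR(y)^{c'}},\qquad p_y:=\PP[\xi_y=1]\ge p.
\end{equation}
Within a class, the variables attached to different sites are independent.

\begin{lem}\label{L:connect}
Let $R_0\ge4$. Let $\gamma$ be an infinite self-avoiding nearest-neighbour path with $\xi_{\gamma_0}=1$, all of whose sites $y$ are good and satisfy $[L^u]_{B_y}<\beta$. Then $\gamma_0$ is connected to infinity in $\cV^u$.
\end{lem}

\begin{proof}
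Call \emph{core of $y$} any connected subset of $\cV(B_y,\alpha)\cap B_y$ of diameter at least $R(y)/5$. By the first inclusion in (\ref{copy2}), each good site has a core, and $\gamma_0$ belongs to one of its own cores.

Let $y$ be good, $R=R(y)$, and $y'\sim y$. Then $B_{y'}\subset B(y,R+2)$, and $B_{y'}$ has radius at least $R-1$. By (\ref{copy2}), the cores of $y$ and of $y'$ lie in $\cV_y^{\alpha/\lambda^4}\cap B(y,R+2)$. Their diameter is at least $(R-1)/5\ge(R+2)/10$. They are thus connected to each other in $\cV_y^{\lambda^4\beta}\cap B(y,2R+4)$, which is contained in $\cV(B_y,\beta)$.

When $y$ lies on $\gamma$, $\cV(B_y,\beta)\subset\cV^u$ by (\ref{low}). So the cluster of $\gamma_0$ in $\cV^u$ contains a core of every $\gamma_n$, and it is infinite.
\end{proof}

The next lemma says that the bad sites carry little current, except on a very unlikely event.

\begin{lem}\label{L:bad}
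For large $R_0$, $\PP[\Psi(\{\text{bad sites}\})>\ep'M]\le e^{-\kappa^2M}$.
\end{lem}

\begin{proof}
Let $t=(1+\kappa^2)/\ep'$. By (\ref{small}), for large $R_0$, $t\Psi(y)/w_{\mathcal C}\le1$ whenever $y\in\mathcal C$. We apply H\"older's inequality with exponents $1/w_{\mathcal C}$, and then independence within each class. This gives
\[
\log\EE\big[e^{t\Psi(\{\text{bad sites}\})}\big]\le\sum_{\mathcal C}w_{\mathcal C}\sum_{y\in\mathcal C}(e-1)\,\PP[y\text{ is bad}]\le C\sum_{R\ge R_0}n_Re^{-cR^{c'}}.
\]
By (\ref{count}), the last expression is at most $M$ for large $R_0$. Markov's inequality concludes.
\end{proof}

Only the sites with $\xi_x=1$ can serve as starting points in Lemma \ref{L:connect}. We now show that they support a measure that is almost as efficient as $\mu$. Define $\mu'(x)=\mu(x)\xi_x/p_x$.

\begin{lem}\label{L:start}
For large $R_0$, outside an event of probability at most $e^{-\kappa^2M}$,
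\begin{equation}\label{muprime}
\mu'(A)\ge(1-\ep)M\quad\text{and}\quad\langle\mu',G\mu'\rangle\le(1+\ep)^2M.
\end{equation}
\end{lem}

\begin{proof}
Let $\hat g=g+1/M$, and let $\|\nu\|^2=\sum_{x,y}\nu(x)\hat g(x,y)\nu(y)=\langle\nu,G\nu\rangle+\nu(A)^2/M$. Take $\nu=\mu'-\mu$. Since $\langle\mu,G\mu\rangle\le M$, (\ref{muprime}) holds as soon as $\|\nu\|^2\le\ep^2M$. With $t=(1+\kappa^2)/\ep^2$, it thus suffices to show that $\log\EE[e^{t\|\nu\|^2}]\le M$.

Let $\nu_{\mathcal C}$ be the restriction of $\nu$ to the class $\mathcal C$, and let $b_{\mathcal C}=t/w_{\mathcal C}^2$. Then $\|\nu\|^2\le\sum_{\mathcal C}\|\nu_{\mathcal C}\|^2/w_{\mathcal C}$, and by H\"older's inequality,
\begin{equation}\label{holder}
\log\EE\big[e^{t\|\nu\|^2}\big]\le\sum_{\mathcal C}w_{\mathcal C}\log\EE\big[e^{b_{\mathcal C}\|\nu_{\mathcal C}\|^2}\big].
\end{equation}
Fix a class $\mathcal C$ with scale $R$, and write $b=b_{\mathcal C}$. The $\nu(x)$, $x\in\mathcal C$, are independent and centered, with values in intervals of length at most $\mu(x)/p$. Let $Y$ be an independent centered Gaussian field with covariance $\hat g$. Hoeffding's lemma gives
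\[
\EE\big[e^{b\|\nu_{\mathcal C}\|^2}\big]=\EE\big[e^{\sqrt{2b}\,\langle\nu_{\mathcal C},Y\rangle}\big]\le\EE\Big[\exp\Big\{\frac b{4p^2}\sum_{x\in\mathcal C}\mu(x)^2Y_x^2\Big\}\Big].
\]
The covariance matrix $\Gamma$ of $(\mu(x)Y_x)_{x\in\mathcal C}$ has non-negative entries, and its row sums are at most $2R^{-a}$, by (\ref{small}) and $G\mu\le1$. Since $bR^{-a}\le C/R$, the matrix $\frac b{2p^2}\Gamma$ has norm at most $\frac12$ for large $R_0$. The last expectation then equals $\det(I-\frac b{2p^2}\Gamma)^{-1/2}$, and its logarithm is at most
\[
\frac b{2p^2}\,\mathrm{tr}\,\Gamma\le Cb\,R^{-a}\mu(\mathcal C)\le C\mu(\mathcal C)/R,
\]
where we used $1/M\le\kappa^2$. So (\ref{holder}) is at most $CM/R_0$, which is at most $M$ for large $R_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:upper}]
Let $\delta>0$ be small, depending only on $u,\beta,\ep$; it is chosen below. We say that $y$ is \emph{atypical} for a field $\chi$ if $|[\chi]_{B_y}|>\delta$ or $|[\chi^2]_{B_y}-g_0|>\delta$. The restriction of $g$ to $B_y$ has operator norm at most $CR(y)^2$. So $[\chi]_{B_y}$ and $[\chi^2]_{B_y}^{1/2}$ are $CR(y)^{1-d/2}$-Lipschitz for the Cameron-Martin norm. For a free field, the first has mean $0$ and the second has second moment $g_0$. By Gaussian concentration, $y$ is atypical for a free field with probability at most $Ce^{-cR(y)}$. By (\ref{count}) and Markov's inequality, for large $R_0$, a free field belongs to
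\[
T=\{\chi;\ \Psi(\{\text{sites atypical for }\chi\})\le\ep'M\}
\]
with probability at least $\frac12$.

Let $t=(1-8\ep)\kappa^2M$. Let $\mathcal G$ be the event that $\Psi(\{\text{bad sites}\})\le\ep'M$, that (\ref{muprime}) holds, and that (\ref{borell}) holds for this choice of $T$ and $t$. Then $\PP[\mathcal G^c]\le3e^{-t}$. We claim that, for large $R_0$, up to a null set,
\begin{equation}\label{empty}
\cD^u_A\cap\{\varphi\in T\}\cap\mathcal G=\emptyset.
\end{equation}
As $\varphi$ is independent of $\omega$, this implies $\frac12\PP[\cD^u_A]\le3e^{-t}$, which is the proposition.

To prove (\ref{empty}), assume that the three events occur, and write $\psi=\psi_0+\sqrt2f$ as in (\ref{borell}). We say that $y$ is \emph{rough} if $|f(z)-f(y)|>\delta$ for some $z\in B_y$. Summing increments along a path from $y$ to $z$, we see that then $\cE_{B_y}(f)\ge c/R(y)$. An edge lies in at most $CR^d$ of the boxes $B_y$ with $R(y)=R$. Therefore, for large $R_0$,
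\[
\Psi(\{\text{rough sites}\})\le C\sum_{R\ge R_0}R^{d+1-a}\,\cE(f)\le\ep'M.
\]
Let $\mathcal B$ be the set of sites that are bad, rough, atypical for $\varphi$, or atypical for $\psi_0$. Then $\Psi(\mathcal B)\le4\ep'M$.

Suppose that $y\notin\mathcal B$ and $[L^u]_{B_y}\ge\beta$, and put $z=\sqrt2(f(y)+\sqrt u)$. By (\ref{iso}) and the triangle inequality in $\ell^2(B_y)$,
\[
(2\beta+g_0-\delta)^{1/2}\le\big[(\psi_0+\sqrt2f+\sqrt{2u})^2\big]_{B_y}^{1/2}\le(g_0+\delta+2\delta|z|+z^2)^{1/2}+\sqrt2\,\delta.
\]
We choose $\delta$ so small that this forces $|z|/\sqrt2\ge\sqrt\beta-\ep\kappa$. Thus,
\begin{equation}\label{high}
y\notin\mathcal B\text{ and }[L^u]_{B_y}\ge\beta\quad\text{imply}\quad|f(y)|\ge(1-\ep)\kappa.
\end{equation}

Now let $\Pi$ be the measure of Lemma \ref{L:paths} for $\sigma=\mu'$. As $\Psi_{\mu'}\le\Psi/p$, the paths meeting $\mathcal B$ have mass at most $4c_1\ep'M/p=\ep M$. By (\ref{muprime}), the other paths have mass at least $(1-2\ep)M$. They start at sites $x\in A$ with $\xi_x=1$, and such sites are not connected to infinity in $\cV^u$. By Lemma \ref{L:connect} and (\ref{high}), each of these paths contains a site where $|f|\ge(1-\ep)\kappa$. So (\ref{thomson}) and (\ref{muprime}) give
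\[
(1-2\ep)(1-\ep)\,\kappa M\le(1+\ep)\,M^{1/2}\,\cE(f)^{1/2}.
\]
Hence $\cE(f)\ge(1-4\ep)^2\kappa^2M>t$. This contradicts (\ref{borell}) and proves (\ref{empty}).
\end{proof}

\section{Tilted interlacements and the lower bound}

In this section we extend the lower bound (\ref{LS}) to all finite sets, see Proposition \ref{P:lower}. The tilt raises the level above $u_*$ in a neighbourhood of $A$, whose thickness varies from point to point. Lemmas \ref{L:depth} and \ref{L:local} will serve again in Section 5.

\medskip
Fix $0<\ep<\frac1{4d}$ and $v=u_*+\ep$. In this section and the next, constants may depend on $\ep$ and $u$. Given a non-empty finite $A$, we define
\[
h^\ep=\frac{(h_A-\ep)_+}{1-2\ep}\wedge1,\qquad W=\{h_A\ge1-\ep\},\qquad r(x)=\dist(x,W^c)\ \text{ for }x\in A.
\]
The function $h^\ep$ is finitely supported and equals $1$ on $W$, and $\cE(h^\ep)\le(1-2\ep)^{-2}\cp(A)$. The function $r(\cdot)\ge1$ is $1$-Lipschitz, and $B(x,r(x)-1)\subset W$.

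\begin{lem}\label{L:depth}
For $r\ge1$, the number of $x\in A$ with $r(x)=r$ is at most $Cr^{d+1}\cp(A)$, and also at most $C(r)\,m(A)$. Consequently, if $\Phi\ge0$ decays faster than any power,
\begin{equation}\label{sumPhi}
\sum_{x\in A}\Phi(r(x))\le\ep\,\cp(A)+C(\Phi)\,m(A).
\end{equation}
\end{lem}

\begin{proof}
If $r(x)=r$, a path in $B(x,r)$ of length at most $dr$ joins $x$ to a site $z$ with $h_A(z)<1-\ep$. Hence $\cE_{B(x,r)}(h_A)\ge c/r$. Summing over $x$ gives the first bound.

Let $x'$ be the last site of $A$ on this path. From $x'$, the walk may follow the path to $z$ and then avoid $A$ forever, so $e_A(x')\ge(2d)^{-dr}\ep$. There are at most $C(r)m(A)$ such sites $x'$, and $|x-x'|\le r$. This gives the second bound.

For (\ref{sumPhi}), use the first bound for $r$ above a large threshold and the second one below it.
\end{proof}

The next lemma uses the notation $D_x,U_x$ of Section 2.

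\begin{lem}\label{L:local}
There is $\delta\in(0,1)$ such that, for $J\ge C$ and $R\ge2$, the following holds. Let $\sigma\ge(1-\delta)v\,e_{D_x}$ be a finite measure on $D_x$. Let $\cS$ be a random set containing the trace of a Poisson process whose intensity is the image of $P_\sigma$ under $X\mapsto X_{\cdot\wedge T_{U_x}}$. Then $x$ is connected to infinity in $\cS^c$ with probability at most $Ce^{-cR^{c'}}$.
\end{lem}

\begin{proof}
Choose $\delta>0$ and $\lambda>1$ such that $s=(1-\delta)v$ satisfies $s/\lambda^2>u_*$. The set $\cS$ stochastically dominates $\{\Lambda^s_x>0\}$. Now apply (\ref{Ey}), (\ref{copy1}) and (\ref{sub}).
\end{proof}

For a function $F\ge0$, we write $\bar F(x)=\frac1{2d}\sum_{y\sim x}F(y)$ and $\varrho=F\bar F$. We denote by $\wt P_x$ the law of the walk among the conductances $\frac1{2d}F(x)F(y)$; only its discrete skeleton will matter. It is reversible for $\varrho$, and it moves as simple random walk where $F$ is locally constant.

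Suppose that $F>0$ and that $F=\sqrt{u_1}$ outside a finite set. Let $\PP_{u_1}$ be the law of the cloud of trajectories with label at most $u_1$. The tilted interlacements of \cite{LS14} have a law $\wt\PP$ with
\begin{equation}\label{Htilt}
H(\wt\PP\,|\,\PP_{u_1})=\cE(F).
\end{equation}
Under $\wt\PP$, the trajectories hitting a finite set $D$, followed from their entrance in $D$, form a Poisson process with intensity $\wt P_{\wt e_D}$, where $\wt e_D(z)=1_D(z)\varrho(z)\wt P_z[\wt H_D=\infty]$. These are Propositions 2.1 and 2.3 of \cite{LS14}. They are stated there for one particular $f=F/\sqrt{u_1}$, but their proofs use only that $f$ is positive and equal to $1$ outside a finite set.

\begin{prop}\label{P:lower}
Let $0<u<u_*$ and $u_1=(1-\ep)u$. For all non-empty finite $A$,
\[
-\log\PP[\cD^u_A]\le\Big(\frac{(\sqrt v-\sqrt{u_1})^2}{(1-2\ep)^2}+\ep\Big)\cp(A)+C\,m(A).
\]
\end{prop}

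\begin{proof}
We take $F=\sqrt{u_1}+(\sqrt v-\sqrt{u_1})h^\ep$. Let $Z$ be the set of sites of $A$ that are connected to infinity in $\cV^{u_1}$. We first show that
\begin{equation}\label{Zbound}
\wt\PP[x\in Z]\le Ce^{-c\,r(x)^{c'}},\quad\text{for }x\in A.
\end{equation}
Let $J$ be a large constant and $R=\lfloor(r(x)-1)/(5J)\rfloor$. We may assume that $R\ge2$. Write $D=D_x$ and $U=U_x$. Then $F=\sqrt v$ on $B(x,5JR)$.

The function $\phi=\wt P_\cdot[H_D<\infty]$ minimizes the tilted Dirichlet form among the functions in $\cH$ equal to $1$ on $D$. As $u_1\le F^2\le v$, we get $\cE(\phi)\le(v/u_1)\cp(D)\le CR^{d-2}$. For $z\in\partial U$, $\phi$ is harmonic for simple random walk in $B(z,JR)$. By Lemma \ref{L:poinc} i), $\phi(z)^2\le CJ^{2-d}$. We fix $J$ large enough for Lemma \ref{L:local} to apply and for $\phi\le\delta$ to hold on $\partial U$. The strong Markov property at $T_U$ then gives, for $y\in D$,
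\begin{equation}\label{escape}
\wt e_D(y)\ge v\,P_y[T_U<\wt H_D]\,(1-\delta)\ge(1-\delta)\,v\,e_D(y).
\end{equation}
The tilted walk moves as simple random walk until it exits $U$, so Lemma \ref{L:local} yields (\ref{Zbound}).

The event $\cD^u_A$ occurs if the trajectories with label in $(u_1,u]$ cover $Z$. They are independent of $Z$ and cover a given site with probability $q=1-e^{-\ep u/g_0}$. By the Harris-FKG inequality, $\PP[\cD^u_A]\ge\EE[q^{|Z|}]$. Hence, by (\ref{entropy}) and (\ref{Htilt}),
\[
-\log\PP[\cD^u_A]\le\cE(F)+\log(1/q)\sum_{x\in A}\wt\PP[x\in Z].
\]
The claim follows from (\ref{Zbound}) and (\ref{sumPhi}).
\end{proof}

\section{Gluing excursions into a random walk}

We now prove the lower bound for the walk, see Proposition \ref{P:walk}. The point at infinity, from which the interlacement trajectories emanate, is replaced by a finite set $\sH$ of hubs. Lemma \ref{L:glue} bounds the cost of gluing a Poisson cloud of excursions from $\sH$ into a single trajectory. Lemma \ref{L:hubs} selects the hubs so that this cost is negligible.

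\medskip
An \emph{excursion} from a finite set $\sH$ is a nearest-neighbour path $\pi=(\pi_0,\dots,\pi_n)$, $n\ge1$, which visits $\sH$ exactly at times $0$ and $n$. Its weight is $w(\pi)=(2d)^{-n}$. The total weight of all excursions is at most $|\sH|$.

\begin{lem}\label{L:glue}
Let $\sH=\{z_0,\dots,z_M\}$, with $M\ge1$ and distinct $z_j$, and let $q_j=g(z_{j-1},z_j)/g_0$. Let $\cS$ be the union of $\sH$ and of the trace of a Poisson process of excursions with intensity $2w$. For every increasing measurable family $\mathcal A$ of subsets of $\Z^d$,
\[
\PP[\cS\in\mathcal A]\le C^M\prod_{j=1}^Mq_j^{-2}\;P_{z_0}[\mathrm{Range}(X)\in\mathcal A].
\]
\end{lem}

\begin{proof}
We have
\begin{equation}\label{expand}
\PP[\cS\in\mathcal A]\le\sum_{n\ge0}\frac{2^n}{n!}\sum_{(\pi^1,\dots,\pi^n)}\ \prod_iw(\pi^i),
\end{equation}
where the inner sum runs over the tuples whose trace, together with $\sH$, belongs to $\mathcal A$.

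Given such a tuple, form a multigraph on $\sH$ with one edge joining the endpoints of each $\pi^i$. Successively for $j=1,\dots,M$, add one or two edges, called \emph{links}, between $z_{j-1}$ and $z_j$, so as to make the degree of $z_{j-1}$ even. The resulting multigraph is connected, all its degrees are even, and it has $\ell\ge n$ edges. Fix an Eulerian orientation. The out-degrees $k_z\ge1$ sum to $\ell$. By the BEST theorem (Theorem 5.6.2 of \cite{St99}), the number of Eulerian circuits starting at $z_0$ is at least
\[
\prod_{z\in\sH}(k_z-1)!\ge c^{M+1}\,24^{\ell}.
\]

Each circuit spells a \emph{word} of $\ell$ letters. A letter is either an excursion (some $\pi^i$ or its reversal), or a sign $\pm$ standing for a link from the current hub $z_j$ to $z_{j\pm1}$. A given word with $n$ excursions comes from at most $n!\,2^n\,2^M$ pairs made of a tuple and a circuit. The three factors account for the order of the excursions, their directions, and the exchange of parallel links. Let $w(\text{word})$ be the product of the weights of its excursions. Then (\ref{expand}) is at most
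\begin{equation}\label{words}
C^M\sum_{\text{words}}4^n\,24^{-\ell}\,w(\text{word})\le C^M\sum_\ell6^{-\ell}\sum_{\text{words of length }\ell}w(\text{word}).
\end{equation}

The \emph{pattern} of a word records, for each letter, whether it is $+$, $-$ or an excursion. There are at most $3^\ell$ patterns of length $\ell$. Given a pattern, cut the discrete skeleton of the walk started at $z_0$ into successive pieces as follows. For an excursion letter, run until the next return to $\sH$. For a sign read at $z_j$, run until the first visit to $z_{j\pm1}$.

Distinct words with this pattern correspond to disjoint events for the walk. Note that $q_j=P_{z_{j-1}}[H_{z_j}<\infty]=P_{z_j}[H_{z_{j-1}}<\infty]$, and that each pair $\{z_{j-1},z_j\}$ is linked once or twice. So, by the strong Markov property, the event attached to a word has probability at least $w(\text{word})\prod_jq_j^2$. On this event the range contains $\sH$ and all excursions of the word, so it belongs to $\mathcal A$. The last sum in (\ref{words}) is therefore at most $3^\ell\prod_jq_j^{-2}\,P_{z_0}[\mathrm{Range}(X)\in\mathcal A]$. Summing over $\ell$ ends the proof.
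\end{proof}

From now on, $A$ is connected, $0\in A$, and $|A|\ge2$. We keep the notation $\ep,v,h^\ep,W,r(\cdot)$ of Section 4. Choose a maximal family of sites $x_1=0,x_2,\dots$ of $A$ such that $|x_i-x_j|>\frac1{10}(r_i\vee r_j)$ for $i\ne j$, where $r_i=r(x_i)$. By maximality and the Lipschitz property of $r(\cdot)$, each $x\in A$ has an index $i=i(x)$ with
\begin{equation}\label{net}
|x-x_i|\le\tfrac19\,(r(x)\wedge r_i).
\end{equation}
With $b=\frac1{4(d+1)}$, we set
\[
\sH_i=\{z;|z-x_i|<r_i^b\}\subset W,\qquad\sH=\bigcup_i\sH_i,\qquad\Sigma=\sum_ir_i^{1/4}.
\]
Note that $2\le|\sH|\le C\Sigma$.

\begin{lem}\label{L:hubs}
For every $\ep'>0$, $\Sigma\le\ep'\cp(A)+C(\ep')\,m(A)$. Moreover, one can enumerate $\sH$ as $z_0=0,z_1,\dots,z_M$ so that $\sum_j\log(2+|z_j-z_{j-1}|)\le C\Sigma$.
\end{lem}

\begin{proof}
Since $h_A(z)\le C\cp(A)\,\dist(z,A)^{2-d}$, we have $r_i\le C\,\mathrm{diam}(A)$. As $A$ is connected, $S=A\cap B(x_i,r_i)$ has at least $cr_i$ points, so $\cp(S)\ge cr_i^{1/3}$. The function $1-h_A$ is subharmonic, vanishes on $S$, and exceeds $\ep$ at some $z\in B(x_i,r_i)$. Lemma \ref{L:poinc} ii), with $s=r_i$ and $Q=B(x_i,3r_i)$, gives $\cE_Q(h_A)\ge cr_i^{1/3}$.

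For each $k$, the boxes $B(x_i,3r_i)$ with $2^k\le r_i<2^{k+1}$ have bounded overlap. So there are at most $C2^{-k/3}\cp(A)$ such indices. The indices with $r_i\ge r$ thus contribute at most $Cr^{-1/12}\cp(A)$ to $\Sigma$. By Lemma \ref{L:depth}, the others contribute at most $C(r)m(A)$. This proves the first claim.

Join $x_i$ to $x_j$ when $i=i(x)$ and $j=i(x')$ for some neighbours $x,x'$ in $A$. By (\ref{net}), such an edge has length at most $C(r_i\wedge r_j)$. Together with the nearest-neighbour edges inside the $\sH_i$, these edges make $\sH$ a connected graph. Take a spanning tree rooted at $0$, and assign each of its edges to the endpoint farther from the root. The sum of $\log(2+\text{length})$ over the edges of the tree is then at most $C|\sH|+C\sum_i\log(2+r_i)\le C\Sigma$. List the vertices in the order of their first visit in a depth-first tour, which crosses each edge twice. The second claim follows from the subadditivity of $t\mapsto\log(2+t)$.
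\end{proof}

\begin{prop}\label{P:walk}
For all finite connected $A\ni0$,
\[
-\log P_0[\cD_A]\le\Big(\frac v{(1-2\ep)^2}+2\ep\Big)\cp(A)+C\,m(A).
\]
\end{prop}

\begin{proof}
The case $|A|=1$ is trivial. Let $\cS_1,\cS_2$ be the traces of two independent Poisson processes of excursions from $\sH$, each with intensity $w$. Let $Z$ be the set of $x\in A\setminus\sH$ that are connected to infinity in $\cS_1^c$. If $Z\subset\cS_2$, then $\sH\cup\cS_1\cup\cS_2$ disconnects $A$ from infinity.

A site $x\notin\sH$ lies on an excursion that follows a shortest path from $\sH$ to $x$ and back. So $\PP[x\in\cS_2]\ge e^{-C\dist(x,\sH)}$. We combine Lemmas \ref{L:glue} and \ref{L:hubs} with the Harris-FKG inequality and (\ref{entropy}). For any law $\wt\PP$ of the first Poisson process, this gives
\begin{equation}\label{walk1}
-\log P_0[\cD_A]\le C\Sigma+H(\wt\PP|\PP)+C\sum_{x\in A}\dist(x,\sH)\,\wt\PP[x\in Z].
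\end{equation}

We take $F=\sqrt v\,h^\ep$. The set $\{F>0\}$ is finite and contains $\overline A\cup\sH$. It is connected, because each of its components meets $A$, by the maximum principle. We let $\wt\PP$ be the Poisson law whose intensity $\wt w(\pi)$ is $\varrho(\pi_0)$ times the $\wt P_{\pi_0}$-probability of following $\pi$. As $F=\sqrt v$ on $\sH$, for excursions in $\{F>0\}$ we have
\[
\wt w(\pi)=v\,w(\pi)\prod_{0<j<n}F(\pi_j)/\bar F(\pi_j).
\]
The total mass of $\wt w$ is $\varrho(\sH)\le v|\sH|$. Since $\varrho$ is stationary, the integral with respect to $\wt w$ of the number of visits to a site $z\notin\sH$ is $\varrho(z)$. Therefore, using $\log t\le t-1$,
\begin{equation}\label{walk2}
\begin{split}
H(\wt\PP|\PP)=\sum_\pi\Big(\wt w\log\frac{\wt w}w-\wt w+w\Big)&\le C|\sH|+\sum_{z\notin\sH,\,F(z)>0}\varrho(z)\log\frac{F(z)}{\bar F(z)}\\
&\le C|\sH|+\sum_{z\notin\sH}F(z)(F-\bar F)(z)\le C\Sigma+\cE(F).
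\end{split}
\end{equation}
In the last step we used that $\sum_zF(F-\bar F)=\cE(F)$, and that $F\ge\bar F$ on $\sH$.

It remains to bound the last sum in (\ref{walk1}). Let $J$ be a large constant. We say that $x\in A$ is \emph{near} if $\dist(x,\sH)\le5Jr(x)^{b/2}$. In this case, $|x-x_i|\le5Jr(x)^{b/2}+r_i^b$ for some $i$. As $r(x)\le r_i+|x-x_i|$, this forces $r(x)\le C(J)r_i$, and then $|x-x_i|\le C(J)r_i^b$. Hence,
\begin{equation}\label{walk3}
\sum_{x\text{ near}}\dist(x,\sH)\le C(J)\sum_ir_i^{b(d+1)}=C(J)\,\Sigma.
\end{equation}

Now let $x\in A$ not be near, with $r=r(x)$ large. Take $R=\lfloor r^{b/2}\rfloor$, $D=D_x$, $U=U_x$, and $Q=B(x,r-1)\subset W$. The box $B(x,5JR)$ lies in $Q$ and does not meet $\sH$. By (\ref{net}), $Q$ contains the set $\sH_{i(x)}$, whose capacity is at least $cr^{b(d-2)}$.

The function $\phi=\wt P_\cdot[H_D<H_\sH]$ minimizes the tilted Dirichlet form among the functions equal to $1$ on $D$ and to $0$ on $\sH$. Comparing it with a Lipschitz cut-off supported in $B(x,6R)$, we find that $\cE_Q(\phi)\le CR^{d-2}$. By Lemma \ref{L:poinc} ii), for $z\in\partial U$,
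\[
\phi(z)^2\le C\big((JR)^{2-d}+r^{-b(d-2)}\big)R^{d-2}\le C\big(J^{2-d}+r^{-b(d-2)/2}\big).
\]
We fix $J$ large enough for Lemma \ref{L:local} to apply and for $\phi\le\delta$ to hold on $\partial U$ when $r$ is large.

By reversibility, the excursions that hit $D$ enter it at $y$ with intensity $\sigma(y)=v\wt P_y[H_\sH<\wt H_D]$. As in (\ref{escape}), $\sigma\ge(1-\delta)v\,e_D$. After entering $D$, these excursions move as simple random walks until they exit $U$. Lemma \ref{L:local} thus gives $\wt\PP[x\in Z]\le Ce^{-cr^{c'}}$. Adjusting $C$, this bound holds for all $x\in A$ that are not near.

Since $\dist(x,\sH)\le r(x)$, it follows from (\ref{sumPhi}) and (\ref{walk1})--(\ref{walk3}) that
\[
-\log P_0[\cD_A]\le\cE(F)+C\Sigma+\ep\,\cp(A)+Cm(A).
\]
We conclude by applying Lemma \ref{L:hubs} with a small enough $\ep'$.
\end{proof}

\section{Denouement}

We now deduce the results of the Introduction from Propositions \ref{P:upper}, \ref{P:lower} and \ref{P:walk}. We then show that the term $m(A)$ is needed.

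\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{P:lower}, applied with a small enough parameter, gives the lower bound on $\log\PP[\cD^u_A]$ in (\ref{main}). As $m(A)\le\cp(A)$, it also gives the first inequality in (\ref{order}).

For the upper bounds, apply Proposition \ref{P:upper} to $\mu=e_A\wedge\rho$. Since $(t-\rho)_+\le t^2/\rho$ and $e_A\le1$,
\[
\mu(A)\ge\cp(A)-m(A)/\rho\quad\text{and}\quad\mu(A)\ge\rho\,\cp(A).
\]
The first inequality, with $\beta$ close to $u_*$ and a small enough parameter, completes the proof of (\ref{main}); the term $\log6$ is absorbed by (\ref{absorb}). The second one gives $\PP[\cD^u_A]\le6e^{-c(u)\cp(A)}$. Together with $\PP[\cD^u_A]\le1-\theta(u)$, this completes the proof of (\ref{order}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The lower bound on $\log P_0[\cD_A]$ is Proposition \ref{P:walk}. For the upper bound we argue as in \cite{Sz17}. Conditionally on $\{0\in\cI^u\}$, the set $\cI^u$ contains the range of a simple random walk started at $0$. So, for every finite $A$,
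\begin{equation}\label{RWRI}
P_0[\cD_A]\le(1-e^{-u/g_0})^{-1}\,\PP[\cD^u_A].
\end{equation}
Now apply (\ref{main}) with a small $u$, and then (\ref{absorb}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
i) We first check that
\begin{equation}\label{capK}
\lim_NN^{2-d}\cp(K_N)=\lim_NN^{2-d}\cp(\overline{K_N})=\tfrac1d\,\cp_{\R^d}(K).
\end{equation}
Let $\phi$ be smooth, compactly supported and equal to $1$ near $K$. For large $N$, $\cp(\overline{K_N})\le\cE(\phi(\cdot/N))$, and $N^{2-d}\cE(\phi(\cdot/N))\to\frac1{2d}\int|\nabla\phi|^2$. Taking the infimum over $\phi$ gives the upper bound.

Conversely, let $\nu$ be a probability on $K$ with finite energy $I(\nu)$ for the Brownian Green function $g_{\R^d}$. Let $\nu_N$ be its image under $z\mapsto\lfloor Nz\rfloor\in K_N$. For $z\neq z'$, the quantity $N^{d-2}g(\lfloor Nz\rfloor,\lfloor Nz'\rfloor)$ is at most $C|z-z'|^{2-d}$, and it tends to $d\,g_{\R^d}(z,z')$. By dominated convergence, $N^{d-2}\langle\nu_N,G\nu_N\rangle\to d\,I(\nu)$. Since $\cp(K_N)\ge\langle\nu_N,G\nu_N\rangle^{-1}$, optimizing over $\nu$ proves (\ref{capK}).

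Next, for a finite set $A$, the function $\phi=h_{\overline A}-h_A$ satisfies $\cE(\phi)=\cp(\overline A)-\cp(A)$. For $x\in A$, we have $e_A(x)=\frac1{2d}\sum_{y\sim x}(\phi(y)-\phi(x))$. By the Cauchy-Schwarz inequality,
\[
m(A)\le2\big(\cp(\overline A)-\cp(A)\big).
\]
So $m(K_N)=o(N^{d-2})$, and (\ref{main}) gives (\ref{K1}) for $u<u_*$. The case $u\ge u_*$ follows by monotonicity. The upper bound in (\ref{K2}) follows from (\ref{RWRI}) and (\ref{K1}) by letting $u\to0$. The lower bound is Theorem 0.1 of \cite{Li17}, since $u_{**}=u_*$.

\smallskip
ii) It suffices to show that $\max_xe_{A_n}(x)\to0$. If not, after translating and passing to a subsequence, $e_{A_n}(0)\ge c>0$ for all $n$. Passing to a further subsequence, there is an infinite self-avoiding path $\gamma$ from $0$, any finite part of which lies in $A_n$ for large $n$.

Pick one site of $\gamma$ on each sphere $\{|x|=j\}$, for $2^k\le j<2^{k+1}$. The uniform probability on these sites has energy at most $Ck2^{-k}$, so their capacity is at least $c2^k/k$. By Wiener's test (see Section 6.5 of \cite{LL10}), the walk a.s.\ visits $\gamma$ infinitely often. Hence $e_{A_n}(0)\to0$, a contradiction.
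\end{proof}

\begin{prop}\label{P:sharp}
For every $u\in(0,u_*)$, there are finite sets $A_n$ with $\cp(A_n)\to\infty$ such that $-\log\PP[\cD^u_{A_n}]/\cp(A_n)$ converges to a limit different from $s=(\sqrt{u_*}-\sqrt u)^2$.
\end{prop}

\begin{proof}
Let $S_0=\overline{\{0\}}$, and let $\mathcal C_\infty$ be the set of sites connected to infinity in $\cV^u$. Suppose that $\PP[\cD^u_S]=e^{-s\,\cp(S)}$ for all non-empty $S\subset S_0$. By inclusion-exclusion, $\mathcal C_\infty\cap S_0$ then has the law of $\cI^s\cap S_0$. With positive probability, $\cI^s$ contains all neighbours of $0$ but not $0$. This cannot happen for $\mathcal C_\infty$, because a site whose neighbours are all vacant is itself vacant. So $-\log\PP[\cD^u_S]\ne s\,\cp(S)$ for some $S$.

Let $A_n$ be a union of $n$ translates of $S$. For fixed $n$, as their mutual distances tend to infinity, $\cp(A_n)\to n\,\cp(S)$ and $\PP[\cD^u_{A_n}]\to\PP[\cD^u_S]^n$. Indeed, $\cD^u_S$ is an increasing limit of local events, and the restrictions of $\cV^u$ to distant finite sets are asymptotically independent. It remains to let the distances grow fast enough with $n$.
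\end{proof}

\begin{remark}
1) Theorem \ref{T1} says that the infinite cluster of $\cV^u$ avoids a set with diffuse equilibrium measure at the same exponential cost as an interlacement at level $(\sqrt{u_*}-\sqrt u)^2$. The proof of Proposition \ref{P:sharp} shows that this resemblance breaks down on the lattice scale. We do not know whether every sequence with $m(A_n)\ge c\,\cp(A_n)$ violates the asymptotics at some level $u$.

2) The dependence of $C(u,\ep)$ on $\ep$ is not explicit, because it involves the constants of (\ref{sub}) and (\ref{super}) at levels close to $u_*$. Finding the second-order term in (\ref{K1}), even for a box, presumably requires quantitative information on the near-critical regime.
\end{remark}

\end{document}
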